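\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\DeclareMathOperator{\dif}{d}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Anti-self-dual manifolds and quasiconformal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
\begin{quote}
{\footnotesize We prove that an anti-self-dual conformal structure is controlled, to all orders and up to
diffeomorphisms, by a bound on its quasiconformal distortion, however large. No bound on the curvature or on a
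Sobolev constant is assumed. Consequently, anti-self-duality is preserved by uniform limits, and the bounded sets
of the moduli space, with respect to the Teichm\"uller distance, are relatively compact in the smooth topology.
The main step is a Liouville theorem: an anti-self-dual manifold which is quasiconformal to $\R^4$ is conformal
to $\R^4$.}
\end{quote}

\section*{Introduction}

Quasiconformal maps allow us to compare two conformal structures without differentiating them. In dimension two
this is enough to control the geometry: the compact Riemann surfaces which are $K$-quasiconformal to a given one
form a compact subset of the moduli space. In higher dimensions this fails for arbitrary conformal structures,
as a uniformly small perturbation can create any amount of curvature.

The four-dimensional counterparts of Riemann surfaces are the anti-self-dual manifolds, that is, those whose
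twistor spaces are complex manifolds \cite{AHS}. They exist in abundance \cite{Tau}, and their moduli spaces are
finite-dimensional \cite{KinKot} but, in general, noncompact \cite{Poo}. Donaldson and Sullivan \cite{DonSul}
showed that the theory of anti-self-dual \emph{connections} needs only a quasiconformal structure on the base.
For the anti-self-duality of the conformal structure itself, two basic questions arise. Is it preserved by uniform
limits, as lower bounds on the scalar curvature are \cite{Gro}, \cite{Bam}? Can a sequence of anti-self-dual
structures degenerate while its distortion stays bounded? The difficulty is that the almost complex structure of the
twistor space involves one derivative of the conformal structure, and the Weyl tensor involves two.

The main compactness theorems in this area are due to Tian and Viaclovsky \cite{TV1}, \cite{TV2}, \cite{TV3} and to
Anderson \cite{And2} (see also \cite{Xu}). They concern representatives of constant scalar curvature, they assume an
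$L^2$-bound on the curvature and a Sobolev or noncollapsing condition, and they produce limits with orbifold
singularities. The regularity theorems for Bach-flat metrics \cite{LasLii}, \cite{ACR} start from metrics which
already have some derivatives. None of these hypotheses is supplied, a priori, by a bound on the distortion. As far
as we know, both questions have remained open, even for distortions close to one.

We answer both of them. We show that \emph{any sequence of anti-self-dual manifolds which are $K$-quasiconformal to
a fixed conformal manifold has a subsequence which converges smoothly, up to diffeomorphisms}
(Theorem \ref{thm:compactness}). Here $K$ is arbitrary, the manifolds need not be compact, and no singularities
form. It follows that \emph{a smooth conformal structure which is a uniform limit of anti-self-dual ones is
anti-self-dual}; in fact, convergence almost everywhere with bounded distortion suffices
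(Theorem \ref{thm:closed}). Also, a bound on the distortion leaves only finitely many deformation types of compact
twistor spaces (Corollary \ref{cor:moduli}).

These results rest on the fact that \emph{an anti-self-dual manifold which is quasiconformal to $\R^4$ is conformally
diffeomorphic to $\R^4$} (Theorem \ref{thm:liouville}). For scalar-flat asymptotically Euclidean metrics this is
a known consequence of the signature formula (see \cite{And2}); in our case nothing is known, to begin with, about
the curvature at infinity. As an application, \emph{a scalar-flat K\"ahler metric on $\C^2$ whose eigenvalues have
bounded ratio has constant coefficients} (Corollary \ref{cor:kahler}). In complex dimension two, this extends the
Liouville theorem of Riebesehl and Schulz \cite{RieSch} for the Monge--Amp\`ere equation.

The central estimate bounds the local $L^2$-norm of the Weyl tensor by the distortion alone
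(Proposition \ref{prop:energy}). A domain of $\R^4$ has signature zero, so this norm is given by a boundary term.
We estimate that term, by two theorems of Cheeger and Gromov, in a representative of bounded geometry adapted to the
quasiconformal map. The idea of combining a chopping of the manifold, a characteristic number and an iteration with
exponent $3/4$ is due to Cheeger and Tian \cite{CheTia}, who used the Euler form of Einstein manifolds. The rescaling
argument is modelled on Anderson's estimate of the harmonic radius \cite{And1}.

Section \ref{s:qc} collects what we need about quasiconformal maps. In Section \ref{s:regular} we introduce the
regular sets and construct the adapted representatives. Section \ref{s:weyl} contains the estimate of the Weyl tensor,
and Section \ref{s:liouville} the Liouville theorem. The two questions are answered in Section \ref{s:limits}.

\section{Quasiconformal maps} \label{s:qc}

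Except where we say otherwise, manifolds are smooth, connected, four-dimensional and without boundary, and conformal
structures are smooth. Homeomorphisms are not assumed to be smooth. We write $B(x,r)$ for open balls and
$B(r)=B(0,r)\subseteq\R^4$. The Euclidean metric is denoted by $e$, and the domains of $\R^4$ carry its conformal
class.

\begin{defn}[see \cite{Vai}]
Let $K\geq1$. A homeomorphism $f:(N,c_N)\to(M,c_M)$ between conformal manifolds is \emph{$K$-quasiconformal} if it is
locally of class $W^{1,4}$ and $\|\dif\!f\|^4\leq K\,|\det\dif\!f|$ almost everywhere. The operator norm and the
determinant are computed with respect to any representatives of $c_N$ and $c_M$.
\end{defn}

The following facts are classical.

\begin{prop} \label{prop:qc}
{\rm (i) (\cite{Vai})} The inverse of a $K$-quasiconformal map is $K^3$-quasiconformal, and its composition with a
$K'$-quasiconformal map is $KK'$-quasiconformal. The Jacobian of a quasiconformal map is nonzero almost everywhere.

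{\rm (ii) (\cite{Vai}, \cite{Res})} If a sequence of $K$-quasiconformal embeddings $F_i$ of a domain of $\R^4$ into
$\R^4$ converges locally uniformly to an embedding $F$, then $F$ is $K$-quasiconformal. Moreover,
$\dif\!F_i\to\dif\!F$ weakly in $L^4_{\rm loc}$ and $\det\dif\!F_i\to\det\dif\!F$ as distributions.

{\rm (iii) (\cite[Theorem 11.14]{Hei})} There is a homeomorphism $\vartheta$ of $[0,\infty)$, depending only on $K$,
such that any $K$-quasiconformal embedding $F:B(t)\to\R^4$ satisfies
$$|F(v)-F(w)|\leq\vartheta\Bigl(\frac{|v-w|}{|v-w'|}\Bigr)\,|F(v)-F(w')|$$
for all $v,w,w'\in\overline{B(t/2)}$ with $v\neq w'$.

{\rm (iv) (\cite{Fer}, \cite{LiiSal})} A $1$-quasiconformal map is a smooth conformal diffeomorphism.
\end{prop}

We also use the global homeomorphism theorem of Zorich, in the following form.

\begin{thm}[\cite{Zor1}, \cite{AgaMar}; see \cite{Zor2}] \label{thm:zorich}
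Let $\Omega$ be $\R^4$ or $\R^4\setminus\{0\}$, and let $F:\Omega\to S^4$ be a local homeomorphism which is
$K$-quasiconformal near each point. Then $F$ extends to a homeomorphism of $S^4$.
\end{thm}

\begin{cor} \label{cor:flat}
Let $\Omega$ be $\R^4$ or $\R^4\setminus\{0\}$, and let $f:\Omega\to(M,c)$ be quasiconformal. If $(M,c)$ is conformally
flat then it is conformally diffeomorphic to $\Omega$.
\end{cor}
\begin{proof}
As $M$ is simply-connected, it has a conformal immersion $D$ into $S^4$ \cite{Kui}. By Theorem \ref{thm:zorich},
applied to $D\circ f$, the map $D$ is injective and omits exactly one point or exactly two points, respectively.
\end{proof}

\section{Regular sets} \label{s:regular}

An oriented conformal manifold $(M,c)$ is \emph{anti-self-dual} if the self-dual part $W^+$ of its Weyl tensor
$W=W^++W^-$ is zero. The \emph{Weyl measure} $\mu=|W|^2\,v_g$, where $v_g$ is the volume form, does not depend on the
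representative $g$ of $c$. It vanishes exactly when $(M,c)$ is conformally flat.

We begin with a form of the well-known interior regularity of anti-self-dual metrics.

\begin{lem}[cf.\ \cite{TV1}, \cite{And2}] \label{lem:elliptic}
There exist $\delta\in(0,\frac1{100})$ and constants $A_k$, $(k\geq0)$, with the following property. Let $\gamma$ be an
anti-self-dual metric on a neighbourhood of $\overline{B(2)}$ with $\|\gamma-e\|_{C^3(B(2))}\leq\delta$. Then there are
a smooth embedding $\psi:B(1)\to B(2)$ and a scalar-flat metric $h$, conformal to $\psi^*\gamma$, such that
$$\psi(0)=0\,,\quad\|\dif\!\psi-{\rm Id}\|\leq\tfrac12\,,\quad\tfrac12\,e\leq h\leq2e\,,\quad
\|h\|_{C^k(B(1))}\leq A_k\,.$$
\end{lem}
\begin{proof}
Fix $\alpha\in(0,1)$ and let $s$ be the scalar curvature of $\gamma$. For $\delta$ small, the equation
$6\Delta_{\gamma}u=su$ has a solution on $B(2)$ with boundary value $1$, and Schauder's estimates give
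$\|u-1\|_{C^{2,\alpha}}=O(\delta)$. The metric $u^2\gamma$ is scalar-flat.

Let $z^1,\ldots,z^4$ be the functions which are harmonic for $u^2\gamma$ and agree on the boundary with the Euclidean
coordinates. Then $\|z-{\rm Id}\|_{C^{3,\alpha}}=O(\delta)$. So $z-z(0)$ is an embedding whose image contains
$\overline{B(3/2)}$. Let $\psi$ be its inverse and let $h=\psi^*(u^2\gamma)$. On $B(3/2)$ we have
$\|h-e\|_{C^{2,\alpha}}=O(\delta)$.

The coordinates are harmonic for $h$, which is scalar-flat and, being anti-self-dual, Bach-flat. Hence (see \cite{TV2})
$$h^{ab}\partial_a\partial_bh_{ij}=-2\Ric_{ij}+Q_{ij}(h,\partial h)\,,\qquad\Delta_h\Ric=R*\Ric\,,$$
where $Q$ is quadratic in $\partial h$ and $R*\Ric$ is bilinear in the curvature and the Ricci tensor. Suppose that
$h$ is bounded in $C^{k,\alpha}$, with $k\geq2$. The second equation is then a linear system for $\Ric$ with
coefficients bounded in $C^{k-2,\alpha}$, so it bounds $\Ric$ in $C^{k,\alpha}$ on a smaller ball. The first equation now
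bounds $h$ in $C^{k+1,\alpha}$ on a still smaller ball, and we conclude by induction.
\end{proof}

From now on $\delta$ is fixed. We say that a ball $B(x,t)$ of a Riemannian manifold is \emph{normal} if $\exp_x$ is a
$2$-bi-Lipschitz diffeomorphism from the ball of radius $t$ in the tangent space onto $B(x,t)$.

\begin{defn}
Let $f:N\to(M,c)$ be a homeomorphism from a Riemannian manifold to a conformal manifold.

1) An open set $S\subseteq N$ is \emph{regular (for $f$)} if there are a smooth embedding $y:f(S)\to B(1)$ and a
representative $\gamma$ of $y_*c$ such that $\|\gamma-e\|_{C^3}\leq\delta$ on $y(f(S))$.

2) A \emph{scale (for $f$)} is a $1$-Lipschitz function $\rho:N\to(0,\infty)$ such that each ball $B(x,\rho(x))$ is
normal and regular.
\end{defn}

Open subsets of regular sets are regular. By dilating a chart in which a representative of $c$ equals $e$ at the
origin, we see that every point has a regular neighbourhood.

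If $\rho$ is a scale, we denote by $d_{\rho}$ the distance obtained by dividing the line element of $N$ by $\rho$.
It is complete, because the compact set $\overline{B(x,\rho(x)/2)}$ contains the $d_{\rho}$-ball of centre $x$ and
radius $1/3$.

\begin{exm}
Let $N=B(1)$. The \emph{regularity radius} $r(x)$ is the supremum of the radii of the regular Euclidean balls which are
centred at $x$ and contained in $B(1)$. It is $1$-Lipschitz and $0<r(x)\leq1-|x|$. Thus $r/2$ is a scale.
\end{exm}

In what follows $C$ denotes a positive constant which depends only on $K$ and may change from line to line; $C_k$ may
also depend on $k$.

\begin{prop} \label{prop:metric}
Let $f:N\to(M,c)$ be a $K$-quasiconformal map from a Riemannian manifold to an anti-self-dual manifold, and let $\rho$
be a scale for $f$. Then $c$ has a complete representative $g$ with the following properties.

{\rm (i)} The injectivity radius of $g$ is at least $1/C$, and $|\nabla^kR|\leq C_k$, $(k\geq0)$.

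{\rm (ii)} The map $f:(N,d_{\rho})\to(M,d_g)$ and its inverse are uniformly continuous, with a modulus of continuity
which depends only on $K$. They send sets of diameter at most $L$ to sets of diameter at most $C(1+L)$.
\end{prop}
\begin{proof}
\emph{Step 1: charts.} Let $x\in N$ and $t=\rho(x)$, and let $y$ be an embedding which shows that $B(x,t)$ is regular.
The map $F=y\circ f\circ\exp_x:B(t)\to B(1)$ is $C$-quasiconformal. Let $\sigma$ be the minimum of $|F(v)-F(0)|$ for
$|v|=t/4$, attained at $v_1$. Then $B(F(0),\sigma)\subseteq F(B(t/4))$; in particular, $\sigma\leq1$.

Replace $y$ by $2(y-F(0))/\sigma$, and multiply the representative $\gamma$ by $4/\sigma^2$. This does not increase
$\|\gamma-e\|_{C^3}$. Now $F(0)=0$, $|F(v_1)|=2$ and $B(2)\subseteq F(B(t/4))$.

Let $v,w\in\overline{B(t/2)}$ be distinct. By Proposition \ref{prop:qc}(iii), $|F|\leq2\vartheta(2)$ on this ball. One of
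the points $0$, $v_1$ is at distance at least $t/8$ from $v$, and the image of one of them is at distance at least $1$
from $F(v)$. Using these points in Proposition \ref{prop:qc}(iii), we obtain
\begin{equation} \label{e:modulus}
\frac{1}{\vartheta\bigl(t/|v-w|\bigr)}\leq|F(v)-F(w)|\leq4\,\vartheta(2)\,\vartheta\bigl(8|v-w|/t\bigr)\;.
\end{equation}

Let $\psi$ and $h$ be given by Lemma \ref{lem:elliptic}. We get a chart $z_x=\psi^{-1}\circ y:U_x\to B(1)$, with
$z_x(f(x))=0$ and $U_x\subseteq f(B(x,t/4))$, and a scalar-flat representative $h_x=z_x^*h$ of $c$ on $U_x$. We put
$U_x(b)=z_x^{-1}(B(b))$. The image under $\psi$ of a ball $B(z,b)\subseteq B(1)$ contains $B(\psi(z),b/2)$. Together
with \eqref{e:modulus}, this shows that for each $b\in(0,1)$ there is $a>0$, depending only on $b$ and $K$, such that:

\quad(a) If $p\in U_x(1-b)$ and $d(x',f^{-1}(p))<a\rho(x)$, then $f(x')\in U_x$ and $|z_x(f(x'))-z_x(p)|<b$.

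\quad(b) If $p,q\in U_x$ and $|z_x(p)-z_x(q)|<a$, then $d(f^{-1}(p),f^{-1}(q))<b\rho(x)$.

\emph{Step 2: changes of charts.} Let $p\in U_x(3/4)\cap U_{x'}(3/4)$. As $\rho$ is $1$-Lipschitz, the ratio
$\rho(x)/\rho(x')$ lies between $3/5$ and $5/3$. By (a) and (b), there are $a_1,a_2\in(0,1/8)$, depending only on $K$,
such that $\tau=z_{x'}\circ z_x^{-1}$ is defined on $B(z_x(p),2a_1)$ and the image under $\tau$ of $P=B(z_x(p),a_1)$
contains $B(z_{x'}(p),a_2)$.

Write $h_{x'}=u^2h_x$, with $u>0$. Both metrics are scalar-flat, so $u$ is harmonic for $h_x$. The integral of $u^4$
over $z_x^{-1}(P)$, with respect to $h_x$, is the $h_{x'}$-volume of this set, and so it lies between $1/C$ and $C$.
Harnack's inequality gives $1/C\leq u\leq C$ on $z_x^{-1}(P)$. The interior estimates then bound, at $p$, the derivatives
of order $k$ of $u$ in the chart $z_x$ by $C_k$.

Thus $\tau$ is an isometry between two metrics which are uniformly equivalent to $e$ and have bounded derivatives at
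$z_x(p)$ and $z_{x'}(p)$. By the transformation law of the Christoffel symbols, the derivatives of order $k$ of $\tau$ at
$z_x(p)$ are also bounded by $C_k$.

\emph{Step 3: patching.} By (a), there is $\theta\in(0,1/4)$, depending only on $K$, such that
$f(B(x,\theta\rho(x)))\subseteq U_x(1/4)$ for all $x$. Choose a maximal set of points $x_j$ for which the balls
$B(x_j,\theta\rho(x_j)/5)$ are disjoint. As $\rho$ is $1$-Lipschitz, the balls $B(x_j,\theta\rho(x_j))$ cover $N$. By
comparing volumes in the normal ball $B(x,\rho(x))$, we see that $B(x,\rho(x)/4)$ meets at most $C$ of the balls
$B(x_j,\rho(x_j)/4)$.

Fix a smooth function $\chi\geq0$ which equals $1$ on $B(1/4)$ and has compact support in $B(1/2)$, and put
$$g=\sum_j(\chi\circ z_{x_j})\,h_{x_j}\;.$$
Near any point at most $C$ terms are nonzero, and at that point at least one coefficient equals $1$. By Step 2, for
every $x\in N$ the expression of $g$ in the chart $z_x$ satisfies $e/C\leq g\leq Ce$ and $\|g\|_{C^k}\leq C_k$ on
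$B(3/4)$. Each point of $M$ is the centre of such a chart, so $g$ is complete and (i) holds.

The first part of (ii) follows from (a) and (b), with $p=f(x)$. It implies the second part, since $d_{\rho}$ and $d_g$
are length distances.
\end{proof}

We shall use the following notion of convergence.

\begin{defn} \label{defn:convergence}
Let $N$ be the union of an increasing sequence of connected open sets $N_i$. The homeomorphisms $f_i:N_i\to(M_i,c_i)$
\emph{converge} to the homeomorphism $f:N\to(M,c)$ if $M$ is the union of an increasing sequence of connected open sets
$V_i$ and there are smooth embeddings $\Phi_i:V_i\to M_i$ such that:

\quad1) $\Phi_i^*c_i\to c$ smoothly on compact sets.

\quad2) $\Phi_i^{-1}\circ f_i\to f$ and $f_i^{-1}\circ\Phi_i\to f^{-1}$ uniformly on each compact set; in particular,
these maps are defined on it for $i$ large.

If the $M_i$ are oriented, we require $M$ to be oriented and the $\Phi_i$ to preserve the orientation.
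\end{defn}

In this situation, if $S\subseteq N$ is compact and $S'$ is a relatively compact neighbourhood of $S$, then
$\Phi_i(f(S))\subseteq f_i(S')$ for $i$ large. Therefore
\begin{equation} \label{e:lsc}
\mu(f(S))\leq\liminf_{i\to\infty}\mu(f_i(S'))\;.
\end{equation}

\begin{prop} \label{prop:limit}
Let $N$ be a conformal manifold, let $N_i$ be as in Definition \ref{defn:convergence}, and let $f_i:N_i\to(M_i,c_i)$ be
$K$-quasiconformal maps onto anti-self-dual manifolds. Suppose that each point of $N$ has a neighbourhood which is regular
for $f_i$, for all large $i$. Then a subsequence converges to a $K$-quasiconformal map from $N$ onto an anti-self-dual
manifold.
\end{prop}
\begin{proof}
Fix a representative metric on $N$. Choose a locally finite cover of $N$ by relatively compact open sets $S_{\alpha}$,
each of which is regular for $f_i$ for all large $i$. Let $\lambda(x)$ be half the supremum of the $t\leq1$ for which
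$B(x,t)$ is normal and lies in some $S_{\alpha}$. Then $\lambda$ is locally bounded away from zero, and so
$\rho(x)=\inf_{x'}\bigl(\lambda(x')+d(x,x')\bigr)$ is a positive $1$-Lipschitz function with $\rho\leq\lambda$.

We may drop finitely many terms and restrict the $f_i$ to a slower exhaustion. So we can assume that
$S_{\alpha}\cap N_i$ is regular for $f_i$, for all $\alpha$ and $i$. Then
$\rho_i=\min\{\rho,\,d(\cdot,N\setminus N_i)\}$ is a scale for $f_i$. On any compact set we have $\rho_i=\rho$ and, since
$d_{\rho}$ is complete, $d_{\rho_i}=d_{\rho}$, for $i$ large.

Let $g_i$ be given by Proposition \ref{prop:metric}, and fix $x_0\in N_1$. By the Cheeger--Gromov compactness theorem
(see \cite{Ham}), a subsequence of $(M_i,g_i,f_i(x_0))$ converges smoothly to a complete pointed manifold $(M,g,p)$,
through embeddings $\Phi_i$. For a further subsequence, the orientations induced by the $\Phi_i$ agree at $p$. They
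define an orientation of $M$ for which $g$ is anti-self-dual.

By Proposition \ref{prop:metric}(ii), on any compact set the maps $\Phi_i^{-1}\circ f_i$ and $f_i^{-1}\circ\Phi_i$ are,
for $i$ large, defined, uniformly bounded and equicontinuous. So a subsequence converges to a pair of mutually inverse
continuous maps $f$ and $f^{-1}$. Finally, apply Proposition \ref{prop:qc}(ii) in small charts in which the conformal
structures of $N$ and $M$ are almost Euclidean. This shows that $f$ is $K'$-quasiconformal for each $K'>K$, and hence
$K$-quasiconformal.
\end{proof}

\section{The Weyl measure} \label{s:weyl}

First we show that a small regularity radius forces the Weyl tensor to be nonzero in a limit.

\begin{prop} \label{prop:blowup}
Let $f_i:B(1)\to(M_i,c_i)$ be $K$-quasiconformal maps onto anti-self-dual manifolds, with regularity radii $r_i$. If
$r_i(0)\to0$ then there is a $K$-quasiconformal map from $\R^4$ onto an anti-self-dual manifold $(M,c)$ with
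$$0<\mu(M)\leq\limsup_{i\to\infty}\mu(M_i)\;.$$
\end{prop}
\begin{proof}
Let $\lambda_i$ be the maximum of $(\frac12-|x|)/r_i(x)$ on $\overline{B(1/2)}$, attained at $x_i$, and let
$t_i=r_i(x_i)$. Then $\lambda_i\geq1/(2r_i(0))$, and we may assume that $\lambda_i$ increases to infinity. If
$|x-x_i|<\lambda_it_i/2$ then $\frac12-|x|>\lambda_it_i/2$, and so $r_i(x)>t_i/2$.

Define $\widetilde{f}_i(x)=f_i(x_i+t_ix)$ for $x\in B(\lambda_i/2)$. Any given ball of radius $1/2$ is regular for
$\widetilde{f}_i$ when $i$ is large, whilst $B(2)$ is not. By Proposition \ref{prop:limit}, a subsequence converges to a
$K$-quasiconformal map $f:\R^4\to(M,c)$, with $(M,c)$ anti-self-dual. The upper bound for $\mu(M)$ follows from
\eqref{e:lsc}.

Suppose that $\mu(M)=0$. By Corollary \ref{cor:flat} there is a conformal diffeomorphism $y:M\to\R^4$, and we may assume
that $y(f(B(3)))\subseteq B(1)$. For $i$ large, $\Phi_i^{-1}(\widetilde{f}_i(B(2)))$ lies in the relatively compact set
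$f(B(3))$, on which $\Phi_i^*c_i\to c$ smoothly. Then $y\circ\Phi_i^{-1}$ shows that $B(2)$ is regular for
$\widetilde{f}_i$, a contradiction.
\end{proof}

\begin{cor} \label{cor:epsilon}
There exist $\varepsilon,\kappa\in(0,1)$, depending only on $K$, with the following property. If $f$ is a
$K$-quasiconformal map from a Euclidean ball $B(x,t)$ onto an anti-self-dual manifold $M$ with
$\mu(M)\leq\varepsilon$, then $B(x,\kappa t)$ is regular.
\end{cor}
\begin{proof}
We may assume that $B(x,t)=B(1)$. If the assertion failed with $\varepsilon=\kappa=1/i$ for each $i\geq2$, we would
obtain a sequence which contradicts Proposition \ref{prop:blowup}.
\end{proof}

To estimate $\mu$ we need two results of Cheeger and Gromov. We denote by $T(X)$ the set of points at distance at most
$1$ from a set $X$.

\begin{thm} \label{thm:CG}
There is a universal constant $A$ for which the following hold.

{\rm (i) (\cite{CG3})} Let $X$ be a compact subset of a complete Riemannian four-manifold whose sectional curvature is
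at most $1$ in absolute value. Then there is a compact four-dimensional submanifold $U$, with smooth boundary and not
necessarily connected, such that $X\subseteq U\subseteq T(X)$ and $\Vol(\partial U)\leq A\Vol(T(X)\setminus X)$, and the
second fundamental form of $\partial U$ is bounded by $A$.

{\rm (ii) (\cite{CG1}, \cite{CG2})} Let $Y$ be a compact oriented Riemannian three-manifold whose sectional curvature is
at most $1$ in absolute value and whose injectivity radius is at least $1$. Then the eta invariant of its signature
operator satisfies $|\eta(Y)|\leq A\Vol(Y)$.
\end{thm}

\begin{lem} \label{lem:signature}
Let $(M,g)$ be a complete anti-self-dual manifold which is homeomorphic to an open set of $\R^4$. Suppose that its
sectional curvature is at most $\Lambda$ in absolute value and its injectivity radius is at least $1/\Lambda$, where
$\Lambda\geq1$. Then, for any compact set $X\subseteq M$, with topological boundary $\partial X$, we have
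$$\mu(X)\leq A(\Lambda)\Vol(T(\partial X))\;,$$
where $A(\Lambda)$ depends only on $\Lambda$.
\end{lem}
\begin{proof}
In this proof `bounded' means bounded in terms of $\Lambda$. Apply Theorem \ref{thm:CG}(i) to the metric $\Lambda g$, and
note that $T(X)\setminus X\subseteq T(\partial X)$. We obtain $U\supseteq X$ whose boundary has bounded second
fundamental form, and volume at most a bounded multiple of $\Vol(T(\partial X))$.

By the Gauss equation, $\partial U$ has bounded curvature. Its geodesics are curves of bounded geodesic curvature in $M$,
and so they cannot form short loops. Hence the injectivity radius of $\partial U$ is bounded away from zero. By
Theorem \ref{thm:CG}(ii) and the scale invariance of $\eta$, the ratio $|\eta(\partial U)|/\Vol(\partial U)$ is bounded.

As $U$ embeds topologically in $\R^4$, its intersection form is zero. The signature theorem for manifolds with boundary
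\cite{APS}, \cite{Gil} therefore gives
$$0=\frac{1}{12\pi^2}\int_U\bigl(|W^+|^2-|W^-|^2\bigr)v_g+\int_{\partial U}\beta-\eta(\partial U)\;.$$
Here $\beta$ is a universal polynomial in the curvature of $g$ and the second fundamental form, and so it is bounded.
Since $W^+=0$, it follows that $\mu(U)$ is at most a bounded multiple of $\Vol(\partial U)$.
\end{proof}

We can now prove the central estimate.

\begin{prop} \label{prop:energy}
Let $f:B(1)\to(M,c)$ be a $K$-quasiconformal map onto an anti-self-dual manifold. Then $\mu\bigl(f(B(1/2))\bigr)\leq C$.
\end{prop}
\begin{proof}
For $t<1$, let $E(t)=\mu\bigl(f(\overline{B(t)})\bigr)$; this is finite and nondecreasing in $t$. Let $r$ be the
regularity radius, and let $g$ be given by Proposition \ref{prop:metric} for the scale $\rho=r/2$.

Let $\sigma\in[\frac12,\frac34]$ and let $\Sigma=\partial B(\sigma)$. Choose a maximal set of points $x_j\in\Sigma$ for
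which the balls $B(x_j,\rho(x_j)/10)$ are disjoint. Then the balls $B(x_j,\rho(x_j)/2)$ cover $\Sigma$. As
$\rho(x_j)\leq1/4$, the integral of $r^{-3}$ over $\Sigma\cap B(x_j,\rho(x_j)/10)$ is at least a universal positive
constant. So there are at most $C\int_{\Sigma}r^{-3}$ points $x_j$.

Each ball $B(x_j,\rho(x_j)/2)$ has $d_{\rho}$-diameter at most $2$. By Proposition \ref{prop:metric} and Bishop's
inequality, the set $T\bigl(f(B(x_j,\rho(x_j)/2))\bigr)$ has $g$-volume at most $C$. Lemma \ref{lem:signature}, with
$X=f(\overline{B(\sigma)})$, now gives
$$E(\sigma)\leq C\int_{\partial B(\sigma)}r^{-3}\;.$$
Let $\frac12\leq t<t+2\ell\leq\frac34$. Averaging over $\sigma\in[t,t+\ell]$, we get
\begin{equation} \label{e:average}
E(t)\leq\frac{C}{\ell}\int_{B(t+\ell)}r^{-3}\,\dif\!x\;.
\end{equation}

Next, we estimate the Lebesgue measure $|S_{\lambda}|$ of $S_{\lambda}=\{x\in B(t+\ell)\,|\,r(x)<\lambda\}$. Suppose that
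$\lambda\leq\kappa\ell$. If $x\in S_{\lambda}$ then $B(x,\lambda)$ is not regular. By Corollary \ref{cor:epsilon}, the ball
$B(x,\lambda/\kappa)\subseteq B(t+2\ell)$ then satisfies $\mu\bigl(f(B(x,\lambda/\kappa))\bigr)>\varepsilon$. A maximal
disjoint family of such balls has at most $E(t+2\ell)/\varepsilon$ members, and the concentric balls of twice the radius
cover $S_{\lambda}$. Thus $|S_{\lambda}|\leq C\lambda^4E(t+2\ell)$. If $\lambda>\kappa\ell$, we simply have
$|S_{\lambda}|\leq|B(1)|\leq C\lambda^4\ell^{-4}$.

With $H=E(t+2\ell)+\ell^{-4}$, we have shown that $|S_{\lambda}|\leq C\min\{H\lambda^4,1\}$ for all $\lambda>0$. Hence
$$\int_{B(t+\ell)}r^{-3}\,\dif\!x=3\int_0^{\infty}\lambda^{-4}\,|S_{\lambda}|\,\dif\!\lambda
\leq C\int_0^{\infty}\min\{H,\lambda^{-4}\}\,\dif\!\lambda\leq CH^{3/4}\;.$$
By \eqref{e:average} and Young's inequality,
\begin{equation} \label{e:iteration}
E(t)\leq C\ell^{-1}H^{3/4}\leq\tfrac{1}{32}\,E(t+2\ell)+C\ell^{-4}\;.
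\end{equation}

Apply \eqref{e:iteration} with $t=\frac34-2^{-k-2}$ and $\ell=2^{-k-4}$, for $k=0,\ldots,m-1$. We obtain
$$E(\tfrac12)\leq32^{-m}E(\tfrac34)+C\sum_{k=0}^{m-1}32^{-k}\,16^k\;.$$
As $E(\frac34)$ is finite, it remains to let $m\to\infty$.
\end{proof}

\section{Anti-self-dual manifolds quasiconformal to the Euclidean space} \label{s:liouville}

The estimate of Proposition \ref{prop:energy} is invariant under dilations, and this leads to the Liouville theorem.

\begin{thm} \label{thm:liouville}
For an anti-self-dual manifold $(M,c)$, the following conditions are equivalent:

\quad{\rm (i)} There is a quasiconformal map from $\R^4$ onto $(M,c)$.

\quad{\rm (ii)} There is a conformal diffeomorphism from $\R^4$ onto $(M,c)$.
\end{thm}
\begin{proof}
Only (i)$\Longrightarrow$(ii) needs a proof. Let $f:\R^4\to(M,c)$ be $K$-quasiconformal. By Corollary \ref{cor:flat}, it is
enough to show that $\mu(M)=0$. Proposition \ref{prop:energy}, applied to larger and larger balls, shows that $\mu(M)$ is
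finite.

Let $N=\R^4\setminus\{0\}$ and define $f_i:N\to M\setminus\{f(0)\}$ by $f_i(x)=f(2^ix)$. As $\mu(M)$ is finite,
$\mu(f_i(S))\to0$ for each relatively compact $S\subseteq N$. By Corollary \ref{cor:epsilon}, for each $x\in N$ the ball
$B(x,\kappa|x|/2)$ is regular for $f_i$ when $i$ is large. By Proposition \ref{prop:limit}, along a subsequence the $f_i$
converge to a quasiconformal map $f_{\infty}:N\to M_{\infty}$. By \eqref{e:lsc}, $M_{\infty}$ is conformally flat, and
Corollary \ref{cor:flat} allows us to identify it with $\R^4\setminus\{0\}$.

Let $P=\{y\in\R^4\,|\,\frac12\leq|y|\leq2\}$. For $i$ large in this subsequence, we have smooth embeddings
$\Phi_i:P\to M$ such that $\Phi_i^*c$ has a representative $e+b_i$ with $b_i\to0$ smoothly. Also,
\begin{equation} \label{e:neck}
2^{-i}\,f^{-1}\circ\Phi_i\longrightarrow f_{\infty}^{-1}\quad\textrm{uniformly on $P$}\;.
\end{equation}

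By the Jordan--Brouwer theorem, the smooth hypersurface $\Phi_i(S^3)$ bounds a compact submanifold $X_i$ of $M$. By
\eqref{e:neck}, there is $a>0$ such that $f^{-1}(\Phi_i(P))$ is disjoint from $B(2^ia)$ for $i$ large. The restriction of
$f_{\infty}^{-1}$ to $S^3$ is a homotopy equivalence into $\R^4\setminus\{0\}$. So \eqref{e:neck} also shows that
$f^{-1}\circ\Phi_i|_{S^3}$ has winding number $\pm1$ about the origin. Consequently,
\begin{equation} \label{e:exhaust}
f(B(2^ia))\subseteq X_i\setminus\Phi_i(P)\;.
\end{equation}

Fix a smooth function $\chi:P\to[0,1]$ which is $0$ near $S^3$ and $1$ near $\partial P$. Modify $c$ on $\Phi_i(P)$ by
replacing $e+b_i$ with $e+\chi b_i$. Then $\Phi_i^{-1}$ identifies a collar of $\partial X_i$ in $X_i$, conformally, with
one side of the unit sphere in $S^4=\R^4\cup\{\infty\}$. Attach to $X_i$ the round ball which lies on the other side. We
obtain a compact oriented conformal manifold $\widehat{X}_i$ without boundary. Its signature is zero, because its second
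homology is carried by $X_i$, which embeds topologically in $\R^4$.

The tensor $W^+$ of $\widehat{X}_i$ is supported in $\Phi_i(P)$, and its $L^2$-norm tends to zero since $\chi b_i\to0$
smoothly. By \eqref{e:exhaust} and the signature formula,
$$\mu\bigl(f(B(2^ia))\bigr)\leq\int_{\widehat{X}_i}|W^-|^2=\int_{\widehat{X}_i}|W^+|^2\longrightarrow0\;.$$
Hence $\mu(M)=0$.
\end{proof}

We can now remove the hypothesis on the Weyl measure from Corollary \ref{cor:epsilon}.

\begin{thm} \label{thm:regularity}
For each $K\geq1$ there is $\kappa_0>0$ such that $B(\kappa_0)$ is regular for every $K$-quasiconformal map from $B(1)$
onto an anti-self-dual manifold.
\end{thm}
\begin{proof}
Otherwise, Proposition \ref{prop:blowup} would give an anti-self-dual manifold which is quasiconformal to $\R^4$ and is
not conformally flat, contrary to Theorem \ref{thm:liouville}.
\end{proof}

In the next statement the metrics are not assumed to be complete.

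\begin{cor} \label{cor:kahler}
{\rm (i)} A scalar-flat anti-self-dual Riemannian manifold which is quasiconformal to $\R^4$ is isometric to $\R^4$.

{\rm (ii)} Let $g$ be a scalar-flat K\"ahler metric on $\C^2$. If the ratio of the largest to the smallest eigenvalue of
$(g_{j\bar{k}})$ is bounded, then $(g_{j\bar{k}})$ is constant.
\end{cor}
\begin{proof}
(i) By Theorem \ref{thm:liouville}, the manifold is isometric to $(\R^4,u^2e)$ for some $u>0$. As it is scalar-flat, $u$
is harmonic, and therefore constant.

(ii) Scalar-flat K\"ahler surfaces are anti-self-dual (see \cite{LeBSin}), and the identity map from $\R^4$ to
$(\C^2,g)$ is quasiconformal. By (i), and because the complex structure is parallel, $g=F^*e$ for some biholomorphism $F$
of $\C^2$. Let $\lambda$ be a holomorphic square root of the complex Jacobian of $F$. The holomorphic matrix
$\lambda^{-1}\dif\!F$ has determinant one, and the ratio of its singular values is bounded. So it is bounded, and hence
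equal to a constant matrix $L$. Then $\dif(L^{-1}F)=\lambda\,{\rm Id}$, and the equality of the mixed derivatives forces
$\lambda$ to be constant.
\end{proof}

\section{Limits of anti-self-dual structures and twistor spaces} \label{s:limits}

The compactness theorem now follows quickly.

\begin{thm} \label{thm:compactness}
Let $N$ be a conformal manifold and let $f_i:N\to(M_i,c_i)$ be $K$-quasiconformal maps onto anti-self-dual manifolds. Then
a subsequence converges, in the sense of Definition \ref{defn:convergence}, to a $K$-quasiconformal map $f$ from $N$ onto
an anti-self-dual manifold $(M,c)$.

In particular, if $N$ is compact then, along this subsequence and for $i$ large, there are diffeomorphisms
$\Phi_i:M\to M_i$ such that $\Phi_i^*c_i\to c$ smoothly.
\end{thm}
\begin{proof}
Each point of $N$ is the image of the origin under a smooth $2$-quasiconformal embedding of $B(1)$. By
Theorem \ref{thm:regularity}, with $2K$ in place of $K$, it has a neighbourhood which is regular for all the $f_i$. Thus
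Proposition \ref{prop:limit} applies. If $N$ is compact then so is $M$. In this case, for $i$ large, $\Phi_i$ is defined on
the whole of $M$ and its image is open and closed in $M_i$.
\end{proof}

Recall that the twistor space of an anti-self-dual manifold is the bundle of its positive orthogonal complex structures,
endowed with the complex structure of \cite{AHS}.

\begin{cor} \label{cor:moduli}
For a family $\mathcal{M}$ of compact anti-self-dual manifolds, the following conditions are equivalent:

\quad{\rm (i)} There are $K\geq1$ and finitely many compact conformal manifolds such that each member of $\mathcal{M}$ is
the image of one of them under a $K$-quasiconformal map.

\quad{\rm (ii)} Every sequence in $\mathcal{M}$ has a subsequence which converges smoothly, up to orientation preserving
diffeomorphisms, to a compact anti-self-dual manifold.

If these conditions hold, then the members of $\mathcal{M}$ belong to finitely many diffeomorphism types, and their
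twistor spaces belong to finitely many deformation types of complex manifolds.
\end{cor}
\begin{proof}
Theorem \ref{thm:compactness} gives (i)$\Longrightarrow$(ii). If (i) fails, we can choose $M_i\in\mathcal{M}$ which is not
the image of any of $M_1,\ldots,M_{i-1}$ under an $i$-quasiconformal map. This sequence has no convergent subsequence,
since any two late terms of such a subsequence would be related by a $2$-quasiconformal diffeomorphism.

If $\Phi_i^*c_i\to c$ smoothly on $M$, then the twistor space of $(M_i,c_i)$ can be identified with that of $(M,c)$ in
such a way that the complex structures converge smoothly. By Kuranishi's theorem \cite{Kur}, for $i$ large they are
deformations of the limit. So (ii) excludes an infinite sequence of distinct diffeomorphism types, or of distinct
deformation types.
\end{proof}

\begin{rem}
The \emph{Teichm\"uller distance} between two conformal structures on a compact manifold is the infimum of $\log K$ over
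the homeomorphisms between them which, together with their inverses, are $K$-quasiconformal. Corollary \ref{cor:moduli}
shows that a sequence in the moduli space of anti-self-dual structures has a smoothly convergent subsequence if and only
if its distance from a fixed structure does not tend to infinity.
\end{rem}

Finally, we identify the limit when the conformal structures themselves converge. By a \emph{measurable conformal
structure} we mean a measurable section of the bundle of conformal classes of inner products.

\begin{thm} \label{thm:closed}
Let $(N,c_0)$ be an oriented conformal manifold. Let $c_i$ be anti-self-dual conformal structures on $N$ for which the
identity maps $(N,c_0)\to(N,c_i)$ are $K$-quasiconformal, and suppose that they converge almost everywhere to a measurable
conformal structure $c_{\infty}$.

{\rm (i)} There is an orientation preserving $K$-quasiconformal map $f$ from $(N,c_0)$ onto a smooth anti-self-dual
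manifold $(M,c)$ such that $c_{\infty}=f^*c$ almost everywhere.

{\rm (ii)} If $c_{\infty}$ is smooth then it is anti-self-dual.

In particular, any smooth conformal structure which is a locally uniform limit of anti-self-dual conformal structures is
anti-self-dual.
\end{thm}
\begin{proof}
(i) Apply Theorem \ref{thm:compactness} to the identity maps. Along a subsequence, the maps $F_i=\Phi_i^{-1}$ converge
locally uniformly to a $K$-quasiconformal map $f:N\to(M,c)$. As the $F_i$ preserve the orientation, so does $f$.

We work in small oriented charts of $N$ and $M$. Let $G_i$, $G$, $H_i$, $H$ be the positive definite matrices of
determinant one which represent $c_i$, $c_{\infty}$, $\Phi_i^*c_i$, $c$, respectively, and put
$$L_i=(H_i\circ F_i)^{1/2}\,\dif\!F_i\;G_i^{-1/2}\,,\qquad L=(H\circ f)^{1/2}\,\dif\!f\;G^{-1/2}\;.$$
As $F_i$ is conformal from $c_i$ to $\Phi_i^*c_i$, we have $\|L_i\|^4=\det L_i=\det\dif\!F_i$.

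The matrices $H_i\circ F_i$ converge uniformly. The matrices $G_i^{-1/2}$ are uniformly bounded and converge almost
everywhere. The $F_i$ are uniformly quasiconformal in the charts, so Proposition \ref{prop:qc}(ii) gives $L_i\to L$ weakly
in $L^4_{\rm loc}$. Thus, for any test function $\varphi\geq0$,
$$\int\varphi\,\|L\|^4\leq\liminf_{i\to\infty}\int\varphi\,\det\dif\!F_i=\int\varphi\,\det\dif\!f=\int\varphi\,\det L\;.$$
On the other hand, $0<\det L\leq\|L\|^4$ almost everywhere, with equality only where $L$ is a conformal matrix. Hence $L$
is conformal almost everywhere; that is, $c_{\infty}=f^*c$.

(ii) If $c_{\infty}$ is smooth then $f:(N,c_{\infty})\to(M,c)$ is $1$-quasiconformal. By Proposition \ref{prop:qc}(iv), it
is an orientation preserving conformal diffeomorphism.

The last assertion follows from (ii), applied on relatively compact domains with $c_0=c_{\infty}$.
\end{proof}

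\begin{exm}
1) The maps $F_i(x)=(|x|^2+i^{-2})^{1/2}\,x$ are $8$-quasiconformal diffeomorphisms of $\R^4$. Away from the origin, the
conformal classes of $F_i^*e$ converge to the pull-back of the Euclidean structure by $x\mapsto|x|\,x$, which is
discontinuous at the origin. So, in Theorem \ref{thm:closed}(i), neither $c_{\infty}$ nor $f$ need be smooth.

2) The Taub--NUT metric is a nonflat Ricci-flat K\"ahler metric on $\C^2$ with the Euclidean volume form \cite{LeB}.
Hence `quasiconformal map' cannot be replaced by `diffeomorphism' in Theorem \ref{thm:liouville}. Likewise, in
Corollary \ref{cor:kahler}(ii) the ratio of the eigenvalues cannot be replaced by their product.
\end{exm}

\end{document}
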